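\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title{Operator Scaling in Deterministic Polylogarithmic Depth and Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that operator scaling is in quasi-NC. Given $m$ rational
$n\times n$ matrices with $b$-bit entries, a deterministic algorithm
decides whether they can be scaled and, if so, finds a scaling with
error $\varepsilon$ in parallel depth and work space
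\[
 O\bigl(\log^5(nmb/\varepsilon)\bigr).
\]
Nothing is assumed about the scaling radius or the spectral gap.
The algorithm also approximates capacities and Brascamp--Lieb constants
and computes approximate Forster transforms. If an exact scaling exists
and has spectral gap $g$, we compute $p$ bits of it in depth and space
$O(\log^5(nmbp/g))$.

The algorithm tries every member of an explicit list of sign matrices
that does not depend on the input. Its analysis rests on a pseudorandom
generator for the matrix Dyson equation whose seed length is
polylogarithmic in the dimension and in the inverse of the spectral
resolution.
\end{abstract}

\maketitle

\section{Introduction}

Matrix scaling is the task of multiplying the rows and columns of a
nonnegative matrix by positive numbers so that it becomes doubly
stochastic. Operator scaling, introduced by Gurvits \cite{Gur}, is its
noncommutative form. It gives algorithms for noncommutative rank
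\cite{GGOW} and Brascamp--Lieb constants \cite{GGOWBL}, and it includes
the computation of Forster transforms \cite{For}.

The input is a tuple $A=(A_1,\dots,A_m)$ of real or complex $n\times n$
matrices, with $n\ge2$. Write
\[
 \Phi(X)=\sum_lA_lXA_l^*,\qquad \Phi^*(X)=\sum_lA_l^*XA_l,\qquad
 \capa(A)=\inf_{Q\succ0}\frac{\det\Phi(Q)}{\det Q}.
\]
The tuple is \emph{doubly stochastic} if $\Phi(I)=\Phi^*(I)=I$.
For $0<\varepsilon<1$, we call $Q\succ0$ an \emph{$\varepsilon$-scaling} if
\begin{equation}\label{eq:scaling}
 \Phi(Q)\succ0\qquad\text{and}\qquad
 \Phi^*\bigl(\Phi(Q)^{-1}\bigr)\succeq(1-\varepsilon)Q^{-1}.
\end{equation}
The matrices $B_l=\Phi(Q)^{-1/2}A_lQ^{1/2}$ then satisfy
$\sum_lB_lB_l^*=I$ and $\sum_lB_l^*B_l\succeq(1-\varepsilon)I$. The
second sum has trace $n$, so it is within $2n\varepsilon$ of $I$ in
trace norm. Such scalings exist for all $\varepsilon$ exactly when
$\capa(A)>0$ \cite{Gur}. A nonnegative matrix $(a_{ij})$ corresponds to
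the tuple $(\sqrt{a_{ij}}E_{ij})$, where the $E_{ij}$ are matrix units.

The standard algorithm is the Sinkhorn--Knopp iteration \cite{SK},
\[
 Q\longmapsto\mathcal F(Q)=\Phi^*\bigl(\Phi(Q)^{-1}\bigr)^{-1}.
\]
Garg, Gurvits, Oliveira and Wigderson \cite{GGOW} proved that a number of
steps polynomial in the input length and $1/\varepsilon$ suffices.
Allen-Zhu, Garg, Li, Oliveira and Wigderson \cite{AGLOW} obtained
polynomial dependence on $\log(1/\varepsilon)$ with a second-order
method. Both bounds allow polynomially many sequential rounds.

He \cite{He} recently identified what governs the number of rounds for
matrices. If $D$ is the logarithmic radius of the scaling factors and
$g$ is the spectral gap of the doubly stochastic scaling, then
\begin{equation}\label{eq:he}
 O\bigl((D+\log n+\log(1/\varepsilon))/g\bigr)
\end{equation}
Sinkhorn--Knopp steps suffice. He also constructed inputs with constant
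gap on which every method with bounded logarithmic updates needs
$\Omega(n)$ rounds. This class includes the second-order methods of
\cite{CMTV,ALOW}, with their prescribed initializations.

Several neighboring problems do have fast parallel algorithms. Liu,
Sidford and Tu \cite{LST} give one for symmetric $M$-matrix scaling.
Bipartite matching, which decides whether a matrix is approximately
scalable, was placed in quasi-NC by Fenner, Gurjar and Thierauf
\cite{FGT}. Chatterjee, Ghosh, Gurjar, Raj and Thierauf \cite{CGGRT}
have now placed it in NC, together with weighted bipartite matching and
noncommutative rank; see also \cite{KS}. Their rank computation decides
whether $\capa(A)>0$, but it does not provide the capacity or a scaling.
For matrices, scaling is a flow problem with a separable convex cost, so
matching techniques apply to it. We know of no such reduction for
operators.

Free probability offers another description of the capacity. Mai and
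Speicher \cite{MS} proved that, for free semicircular variables $s_l$,
the Fuglede--Kadison determinant of $\sum_lA_l\otimes s_l$ is
$e^{-1/2}\capa(A)^{1/2n}$. Large random matrices approximate free
variables. Their resolvents obey the matrix Dyson equation
\cite{HLN,AEKN}, and their extreme singular values obey the bounds of
Haagerup and Thorbj{\o}rnsen \cite{HT}. Landa and Kluger \cite{LK} use a
resolvent to estimate row and column normalizations of a noisy data
matrix. It is harder to use this connection deterministically. Matching
moments resolves the spectrum at scale $\eta$ only when the number of
moments is polynomial in $1/\eta$, and scaling needs $\eta$ polynomially
small. Enumerating such a sample space takes exponential work.

This paper answers three questions left by these results.
\begin{enumerate}
\item Can every scalable operator be scaled deterministically in
polylogarithmic depth, or in polylogarithmic space?
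\item How strongly must the depth depend on the parameters in
\eqref{eq:he}?
\item Can polylogarithmically many random bits reproduce the Dyson
equation at polynomially small scales?
\end{enumerate}

\subsection{Main Results}
We say that a computation runs in \emph{depth and space} $O(s)$ if it is
performed by bounded fan-in Boolean circuits of depth $O(s)$ and size
$2^{O(s)}$ that can be constructed in space $O(s)$. A deterministic
Turing machine can then perform it in work space $O(s)$ \cite{Bor}.
The class quasi-NC corresponds to polylogarithmic $s$. A complex number
is called rational if its real and imaginary parts are.

\head{Scaling without assumptions.}
Our main theorem covers every input.

\begin{theorem}\label{thm:main}
Let $A$ be a tuple of $m$ rational $n\times n$ matrices with $b$-bit
entries, and let $0<\varepsilon<1$. In depth and space
$O(\log^5(nmb/\varepsilon))$, a deterministic algorithm decides whether
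$\capa(A)>0$. If so, it outputs a rational $\varepsilon$-scaling $Q$ that
also satisfies
\[
 (1-\varepsilon)\frac{\det\Phi(Q)}{\det Q}\le\capa(A)
 \le\frac{\det\Phi(Q)}{\det Q}.
\]
\end{theorem}

Thus operator scaling and capacity are in quasi-NC, even at
quasi-polynomially small error. To our knowledge this is the first
deterministic algorithm for either problem with polylogarithmic depth or
space. The circuits have quasi-polynomial size, and we do not prove
membership in NC. We have not optimized any exponent, and the algorithm
is not meant to be practical.

\head{Brascamp--Lieb constants and Forster transforms.}
Let $L_j:\mathbb R^d\to\mathbb R^{d_j}$, $1\le j\le r$, be surjective,
and let $p_j>0$ satisfy $\sum_jp_jd_j=d$. By Lieb's theorem \cite{Lieb},
written in its dual form, the Brascamp--Lieb constant is given by
\begin{equation}\label{eq:BL}
 \mathrm{BL}^{-2}=\inf_{Q\succ0}
 \frac{\prod_j\det(L_jQL_j^*)^{p_j}}{\det Q}.
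\end{equation}

\begin{corollary}\label{cor:BL}
Suppose that the data are rational, of total length $b$, and that the
$p_j$ have common denominator $a$. In depth and space
$O(\log^5(ab/\varepsilon))$ one can decide whether $\mathrm{BL}<\infty$.
If so, one can approximate $\mathrm{BL}$ within a factor $1+\varepsilon$
and find $Q\succ0$ with
\[
 \sum_jp_j\,Q^{1/2}L_j^*(L_jQL_j^*)^{-1}L_jQ^{1/2}\succeq(1-\varepsilon)I.
\]
\end{corollary}

When $d_j=1$ and $p_j=d/r$, the matrix $Q^{1/2}$ is an approximate
Forster transform.

\head{High accuracy from the endpoint gap.}
Suppose that $Q_*\succ0$ is an exact scaling, meaning that
$B_l=\Phi(Q_*)^{-1/2}A_lQ_*^{1/2}$ is doubly stochastic. Put
$\Psi(X)=\sum_lB_lXB_l^*$. The \emph{endpoint gap} is one minus the
largest eigenvalue of $\Psi^*\Psi$ on traceless Hermitian matrices. For
nonnegative matrices it is the gap in \eqref{eq:he}.

\begin{theorem}\label{thm:gap}
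Let $A$ be as in Theorem~\ref{thm:main}, with an exact scaling $Q_*$
whose endpoint gap is at least $g>0$. Given $g$ and an integer $p\ge1$,
one can compute in depth and space $O(\log^5(nmbp/g))$ a rational
matrix $Q$ such that, for some $c>0$,
\[
 (1-2^{-p})Q_*\preceq cQ\preceq(1+2^{-p})Q_*.
\]
\end{theorem}

In comparison with \eqref{eq:he}, the radius $D$ is absent, and both
$1/g$ and the number of bits enter through their logarithms.

\head{One explicit list for all inputs.}
These results follow from a statement about arbitrary real or complex
tuples. For an $nk\times nk$ matrix $W=\sum_{a,a'}W_{aa'}\otimes E_{aa'}$,
let $\tau(W)=k^{-1}\sum_aW_{aa}$ be its normalized partial trace.

\begin{theorem}\label{thm:list}
Given $n,m,\varepsilon$, put $s=\log^5(nm/\varepsilon)$. There are
integers $k\le K\le2k$ with $k=(nm/\varepsilon)^{O(1)}$, and a list of
$2^{O(s)}$ tuples $(G_1,\dots,G_m)$ of $K\times k$ sign matrices,
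constructible in space $O(s)$, with the following property. For every
$A$ with $\capa(A)>0$, and for at least half of the tuples in the list,
\[
 M=k^{-1/2}\sum_lA_l\otimes G_l
\]
has full column rank and $\tau\bigl((M^*M)^{-1}\bigr)$ is an
$\varepsilon$-scaling of $A$.
\end{theorem}

\subsection{Overview of the Techniques}

\head{Scaling through the Dyson equation.}
With $\alpha$ close to $K/k$, the Dyson equation predicts that
$\tau((M^*M)^{-1})$ is close to a solution of
\begin{equation}\label{eq:dyson}
 Q^{-1}=\alpha\,\Phi^*\bigl((I+\Phi(Q))^{-1}\bigr).
\end{equation}
For $\alpha$ slightly larger than $1$, such a $Q$ is an approximate
scaling. We carry out the analysis in the coordinates in which $Q=I$.
The algorithm does not need to know these coordinates, which is why the
scaling radius plays no role.

\head{Blocks of geometrically decreasing size.}
We add the rows of $M$ gradually while removing a regularizer, at a rate
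that keeps the partial trace of the resolvent constant. This is a
discrete method of characteristics \cite{SW}, and it resembles the
moving barrier of \cite{BSS}. The main new step concerns a whole block
of rows. If the regularizer has size $v$, then about $vk/\log^2k$ new
rows are nearly orthogonal in the inner product defined by the current
resolvent. The next resolvent is therefore close to a polynomial of
degree $O(\log k)$ in the new signs, however small $v$ is and however it
depends on the old signs. Thus $O(\log k)$-wise independence suffices
within a block, and $O(\log^3k)$ blocks make $v$ polynomially small. The
schedule is analogous to repeated randomness extraction \cite{WZ}.

\head{Removing the regularizer.}
The last piece of the regularizer depends on the unknown $Q$, so we must
show that it is negligible. We take $\alpha-1<1/n$. No nonempty set of
rows can then exactly balance a set of columns, and this gives the
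linearization of \eqref{eq:dyson} an inverse polynomial gap for every
input. The gap implies that, shortly before the last row, very few
eigenvalues are small. The remaining rows lift those eigenvalues.

\subsection{Organization of the Paper}
Section~\ref{sec:prelim} fixes notation and lists the tools we cite.
Section~\ref{sec:law} constructs and analyzes the generator.
Section~\ref{sec:list} proves Theorem~\ref{thm:list}, and
Section~\ref{sec:alg} derives the algorithms.

\section{Preliminary}\label{sec:prelim}

All arguments hold over both $\mathbb R$ and $\mathbb C$. We write
$\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_q$ for the operator, Frobenius
and Schatten norms, and $\langle X,Y\rangle=\tr(X^*Y)$. Constants in
$O(\cdot)$ are absolute. The map $\tau$ is positive and satisfies
$\|\tau W\|\le\min\{\|W\|,\|W\|_1/k\}$. A positive map $\Psi$ satisfies
$\|\Psi(X)\|\le\|\Psi(I)\|\|X\|$ for Hermitian $X$.

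For a tuple $B$ we write $\Psi(X)=\sum_lB_lXB_l^*$ and
$\Psi^*(X)=\sum_lB_l^*XB_l$. Random signs are always uniform on
$\{\pm1\}$. If the $G_l$ are $\Delta\times k$ matrices of pairwise
independent signs and $N=k^{-1/2}\sum_lB_l\otimes G_l$, then
\begin{equation}\label{eq:means}
 \E NWN^*=\Psi(\tau W)\otimes I_\Delta,\qquad
 \E N^*(X\otimes I_\Delta)N=\frac\Delta k\,\Psi^*(X)\otimes I_k.
\end{equation}
If $\Psi^*(I)\preceq I$, then for every block matrix $W$,
\begin{equation}\label{eq:HS}
 \sum_{l,l',a,a'}\|B_lW_{aa'}B_{l'}^*\|_F^2\le\|W\|_F^2.
\end{equation}

Let $\xi_\iota,\xi'_\kappa$ be independent signs, and let $q\ge2$ be
even. We use the decoupling inequality \cite[Section~6.1]{Ver},
\begin{equation}\label{eq:dec}
 \E\Bigl\|\sum_{\iota\ne\kappa}\xi_\iota\xi_\kappa C_{\iota\kappa}\Bigr\|_q^q
 \le4^q\,\E\Bigl\|\sum_{\iota,\kappa}\xi_\iota\xi'_\kappa C_{\iota\kappa}\Bigr\|_q^q,
\end{equation}
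and the noncommutative Khintchine inequality \cite{Buc},
\begin{equation}\label{eq:nck}
 \Bigl(\E\Bigl\|\sum_\iota\xi_\iota C_\iota\Bigr\|_q^q\Bigr)^{1/q}
 \le\sqrt q\,\max\bigl\{\|\mathrm{row}(C_\iota)\|_q,\|\mathrm{col}(C_\iota)\|_q\bigr\}.
\end{equation}
Here $\mathrm{row}$ and $\mathrm{col}$ arrange the matrices in one block
row or one block column. We also use the Efron--Stein inequality: if a
matrix $F$ depends on $r$ independent variables, and changing one of
them moves $F$ by at most $c$ in Frobenius norm, then
$\E\|F-\E F\|_F^2\le rc^2/2$.

Products, inverses and characteristic polynomials of rational matrices
of total length $w$ can be computed in depth and space $O(\log^2w)$
\cite{BCP,Ber}. The signs of the coefficients of the characteristic
polynomial decide whether a Hermitian matrix is positive definite or
semidefinite.

The next bound is of a standard type \cite{LSW,GGOW}. We include its
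proof.

\begin{lemma}\label{lem:cert}
If $Q$ is an $\varepsilon$-scaling and $n\varepsilon<1$, then
$\capa(A)\ge(1-n\varepsilon)^n\det\Phi(Q)/\det Q$.
\end{lemma}

\begin{proof}
Let $B_l=\Phi(Q)^{-1/2}A_lQ^{1/2}$. We must show that
$\det\Psi(X)\ge(1-n\varepsilon)^n\det X$ for $X\succ0$. Write each $B_l$
in eigenbases of $\Psi(X)$ and $X$, and put
$w_{ij}=\sum_l|(B_l)_{ij}|^2$. The eigenvalues of the two matrices are
related by $y_i=\sum_jw_{ij}x_j$. The row sums of $w$ are $1$ and its
column sums are at least $1-\varepsilon$. Hence, if
$|\mathcal I|+|\mathcal J|>n$,
\[
 \sum_{i\in\mathcal I,j\in\mathcal J}w_{ij}
 \ge(1-\varepsilon)|\mathcal J|-(n-|\mathcal I|)
 \ge(1-n\varepsilon)(|\mathcal I|+|\mathcal J|-n).
\]
By the max-flow min-cut theorem, $w\ge(1-n\varepsilon)w'$ entrywise for
some doubly stochastic $w'$. So
$y_i\ge(1-n\varepsilon)\prod_jx_j^{w'_{ij}}$. Multiply over $i$.
\end{proof}

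\section{A pseudorandom Dyson law}\label{sec:law}

Let $k\le K\le2k$ and $0<\eta\le1/2$. Put
\[
 q=2\lceil10\log_2k\rceil,\qquad \theta=c_0q^{-2},\qquad
 v_s=1-(1-\eta)s/K\quad(0\le s\le K),
\]
where $c_0>0$ is a small rational constant fixed in
Lemma~\ref{lem:block}. Thus $v_s$ decreases from $1$ to $\eta$.

\begin{definition}\label{def:adm}
Random $K\times k$ sign matrices $G_1,\dots,G_m$ are
\emph{$\eta$-admissible} if there are cut points $0=s_0<\dots<s_J=K$,
with $J\le k^{1/10}$, such that the following hold. Block $j$ consists
of rows $s_{j-1}+1,\dots,s_j$ of all the $G_l$.
\begin{enumerate}
\item[(i)] For every $j$, $s_j-s_{j-1}\le\theta kv_{s_j}$.
\item[(ii)] The blocks are independent, and the signs within each block
are $2q$-wise independent.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:law}
Let $k$ exceed an absolute constant, with $m\le k$ and
$\max\{n,1/\eta\}\le k^{1/100}$. Let $B$ be any tuple and let
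$U,Q\succ0$. Put
\[
 P=(U+\Psi(Q))^{-1},\qquad V=Q^{-1}-\frac Kk\Psi^*(P),
\]
and assume $V\succeq\eta Q^{-1}$. If $(G_l)$ is $\eta$-admissible and
$M=k^{-1/2}\sum_lB_l\otimes G_l$, then with probability at least
$1-k^{-1/10}$,
\[
 (1-k^{-1/10})Q\preceq
 \tau\Bigl(\bigl(V\otimes I+M^*(U^{-1}\otimes I)M\bigr)^{-1}\Bigr)
 \preceq(1+k^{-1/10})Q.
\]
\end{theorem}

We assume the stated bounds on $k$ throughout this section.

\subsection{The generator}\label{sec:gen}
Choose the cut points backwards from $K$, passing from $s'$ to
$s=\max\{0,s'-\lfloor\theta kv_{s'}\rfloor\}$. Since $\theta k\eta\ge2$,
every step but the last has $v_s\ge(1+\theta/8)v_{s'}$. Hence
$J=O(\theta^{-1}\log(1/\eta))=O(\log^3k)$. Adding further cut points
preserves (i), because $v_s$ is decreasing.

Index the at most $2mk^2$ signs by distinct elements of a field
$\mathbb F_{2^r}$ with $r=O(\log k)$. For each block, choose an
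independent uniform polynomial of degree less than $2q$ over this field.
Read each sign from the first bit of the value at its index. This gives
(ii), with $2qrJ=O(\log^5k)$ random bits in total. Each sign can be
computed from these bits in space $O(\log^5k)$.

\subsection{Concentration of Gram matrices}
The following estimate uses the iterated Khintchine argument of Haagerup
and Pisier \cite{HP}.

\begin{lemma}\label{lem:gram}
Suppose that $\Psi(I)\preceq I$ and $\Psi^*(I)\preceq I$. Let the $G_l$
have at most $2k$ rows and columns, and let their signs be $2q$-wise
independent. Put $N=k^{-1/2}\sum_lB_l\otimes G_l$ and $Z=XNY$, where
$X,Y$ are fixed square matrices. Let $\sigma_1=\|\E ZZ^*\|$ and
$\sigma_2=\|\E Z^*Z\|$. Then, for an absolute constant $C_0$,
\[
 \bigl(\E\|ZZ^*-\E ZZ^*\|^q\bigr)^{1/q}
 \le C_0q\Bigl(\sqrt{\sigma_1\sigma_2}+\sigma_2+\|X\|^2\|Y\|^2\sqrt{n/k}\Bigr).
\]
The same holds with $N^*$ in place of $N$.
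\end{lemma}

\begin{proof}
We bound the larger quantity $\E\tr(ZZ^*-\E ZZ^*)^q$. It is the mean of a
polynomial of degree at most $2q$, so we may assume full independence.
Write $Z=\sum_\iota\xi_\iota Z_\iota$, where $\iota=(l,s,a)$ and
$Z_\iota=k^{-1/2}X(B_l\otimes E_{sa})Y$. Then
\[
 ZZ^*-\E ZZ^*=\sum_{\iota\ne\kappa}\xi_\iota\xi_\kappa Z_\iota Z_\kappa^*.
\]
Apply \eqref{eq:dec}, and then \eqref{eq:nck} once in each family of
signs. The resulting bound is $O(q)$ times the largest Schatten $q$-norm
of four arrangements of the blocks $Z_\iota Z_\kappa^*$. Each
arrangement has rank at most $8k^5\le2^q$, so it suffices to bound
operator norms.

Placing all blocks in one row, or all in one column, gives norm
$\|\sum_{\iota,\kappa}Z_\iota Z_\kappa^*Z_\kappa Z_\iota^*\|^{1/2}
\le\sqrt{\sigma_1\sigma_2}$. Placing $Z_\iota Z_\kappa^*$ in position
$(\iota,\kappa)$ gives $\mathrm{col}(Z_\iota)\mathrm{col}(Z_\iota)^*$,
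which has norm $\sigma_2$.

The last arrangement places $Z_\iota Z_\kappa^*$ in position
$(\kappa,\iota)$. With $W=YY^*$ and $\kappa=(l',s',a')$,
\[
 Z_\iota Z_\kappa^*=k^{-1}X\bigl(B_lW_{aa'}B_{l'}^*\otimes E_{ss'}\bigr)X^*.
\]
Remove $X$ and $X^*$ at the cost of a factor $\|X\|^2$. What remains is
the tensor product of the unitary $\sum_{s,s'}E_{s's}\otimes E_{ss'}$
with a matrix whose blocks are $k^{-1}B_lW_{aa'}B_{l'}^*$. By
\eqref{eq:HS}, its norm is at most $\|W\|_F/k\le\|Y\|^2\sqrt{2n/k}$.

Finally, $N^*=k^{-1/2}\sum_lB_l^*\otimes G_l^{\mathsf T}$ satisfies the
same hypotheses as $N$.
\end{proof}

\subsection{Evolution of the resolvent}
In Theorem~\ref{thm:law}, replace $B_l$, $U$ and $V$ by
$P^{1/2}B_lQ^{1/2}$, $P^{1/2}UP^{1/2}$ and $Q^{1/2}VQ^{1/2}$. The matrix
being inverted is multiplied on both sides by $Q^{1/2}\otimes I$. We may
therefore assume $P=Q=I$, that is,
\begin{equation}\label{eq:normal}
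 U=I-\Psi(I)\succ0,\qquad \frac Kk\Psi^*(I)\preceq(1-\eta)I.
\end{equation}
Let $g_{l,r}$ be row $r$ of $G_l$. Define
\begin{gather*}
 R_r=k^{-1/2}\sum_lB_l\otimes g_{l,r},\qquad
 \Sigma=k^{-1}\Psi^*(I)\otimes I_k,\\
 S_s=I-s\Sigma+\sum_{r\le s}R_r^*U^{-1}R_r,\qquad
 W_s=S_s^{-1},\qquad e_s=\|\tau W_s-I\|.
\end{gather*}
By \eqref{eq:normal}, $\|\Sigma\|\le v_s-v_{s+1}\le1/k$, and so
$S_s\succeq I-s\Sigma\succeq v_sI$ for every choice of signs. We have
$e_0=0$, and the theorem asserts that $e_K\le k^{-1/10}$.

We first determine what independent rows would do.

\begin{lemma}\label{lem:indep}
Fix the first $s$ rows, and suppose that $v_s^2e_s\le k^{-1/8}$. Let
$s<s'\le K$, and let all signs in rows $s+1,\dots,s'$ be independent.
Then $\bar Q=\E\,\tau W_{s'}$ satisfies
\[
 v_{s'}^2\|\bar Q-I\|\le v_s^2e_s+k^{-2/5},\qquad
 \E\|\tau W_{s'}-\bar Q\|_F^2\le k^{-4/5}.
\]
\end{lemma}

\begin{proof}
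Deleting one term $R_j^*U^{-1}R_j$ from $S_r$ increases its inverse by a
positive semidefinite matrix of rank at most $n$ and norm at most
$1/\eta$. Replacing one row therefore moves $\tau W_r$ by at most
$2n/(k\eta)$ in Frobenius norm. By Efron--Stein,
\begin{equation}\label{eq:ES}
 \E\|\tau W_r-\E\,\tau W_r\|_F^2\le\frac{4n^2}{k\eta^2}\le k^{-4/5}.
\end{equation}
This proves the second assertion.

Put $\bar e_r=\|\E\,\tau W_r-I\|$. We claim that, if $s\le r<s'$ and
$\bar e_r\le1/8$, then
\begin{equation}\label{eq:step}
 v_{r+1}^2\bar e_{r+1}\le v_r^2\bar e_r+O(n^2\eta^{-3}k^{-3/2}).
\end{equation}
Over at most $2k$ steps these errors sum to at most $k^{-2/5}$.
Induction then gives $\bar e_r\le2\eta^{-2}k^{-1/8}\le1/8$ throughout,
and the first assertion follows.

To prove \eqref{eq:step}, write
\[
 R=R_{r+1},\qquad W=(S_r-\Sigma)^{-1},\qquad H=U+RWR^*.
\]
The matrix $W$ is independent of $R$, and $\|W\|\le1/v_{r+1}$. The
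resolvent and Woodbury identities give
\begin{equation}\label{eq:wood}
 W_r=W-W\Sigma W+W\Sigma W_r\Sigma W,\qquad W_{r+1}=W-WR^*H^{-1}RW.
\end{equation}
Let $\tilde e=\|\E\,\tau W-I\|$, so that
$\tilde e\le\bar e_r+1/(k\eta^2)\le1/4$. By \eqref{eq:means} and
\eqref{eq:normal},
\[
 \bar H:=\E H=I+\Psi(\E\,\tau W-I),\qquad \|\bar H-I\|\le\tilde e.
\]
Given $W$, the matrix $RWR^*-\Psi(\tau W)$ is a sum over pairs of
distinct signs, with coefficients $k^{-1}B_lW_{aa'}B_{l'}^*$. By
orthogonality and \eqref{eq:HS}, its mean squared Frobenius norm is at
most $2\|W\|_F^2/k^2\le2n/(k\eta^2)$. The argument for \eqref{eq:ES} also
applies to $W$. Together these give
\begin{equation}\label{eq:Hvar}
 \bigl(\E\|H-\bar H\|^2\bigr)^{1/2}\le4n\eta^{-1}k^{-1/2}.
\end{equation}

For every outcome,
\begin{equation}\label{eq:replace}
 \bigl\|\tau\bigl(WR^*(H^{-1}-\bar H^{-1})RW\bigr)\bigr\|
 \le\frac{6(n+\|R\|_F^2)}{k\eta^2}\,\|H-\bar H\|.
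\end{equation}
Indeed, if $\|H-\bar H\|\le1/4$, then
$\|H^{-1}-\bar H^{-1}\|\le3\|H-\bar H\|$, and we use the trace norm bound
for $\tau$. Otherwise we bound the two terms separately. The matrix
$WR^*H^{-1}RW$ lies between $0$ and $W$ and has rank at most $n$, so its
trace is at most $n/\eta$. The trace of $WR^*\bar H^{-1}RW$ is at most
$\frac43\eta^{-2}\|R\|_F^2$. This proves \eqref{eq:replace}.

Since $\E\|R\|_F^4\le3(\E\|R\|_F^2)^2\le3n^2$, Cauchy--Schwarz and
\eqref{eq:Hvar} bound the mean of \eqref{eq:replace} by
$O(n^2\eta^{-3}k^{-3/2})$. From \eqref{eq:wood} and \eqref{eq:means} we
obtain, in operator norm,
\[
 \E\,\tau W_{r+1}-\E\,\tau W_r=\E\,\tau(W\Sigma'W)+O(n^2\eta^{-3}k^{-3/2}),
\]
where $\Sigma'=k^{-1}\Psi^*(I-\bar H^{-1})\otimes I_k$. Now
\[
 \|\Sigma'\|\le\tfrac43\tilde e\,(v_r-v_{r+1}),\qquad
 \E\,\tau(W^2)\preceq v_{r+1}^{-1}\E\,\tau W\preceq\tfrac54v_{r+1}^{-1}I.
\]
So the main term has norm at most $2x\tilde e$, where
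$x=v_r/v_{r+1}-1\le1/(k\eta)$. Hence
$\bar e_{r+1}\le(1+x)^2\bar e_r+O(n^2\eta^{-3}k^{-3/2})$, which gives
\eqref{eq:step}.
\end{proof}

The next lemma is the derandomization step. The amount of independence
that it needs does not grow as $v_{s'}$ decreases.

\begin{lemma}\label{lem:block}
Fix the first $s$ rows, and suppose that $v_s^2e_s\le k^{-1/8}$. Let
$0<s'-s\le\theta kv_{s'}$, and let the signs in rows $s+1,\dots,s'$ be
$2q$-wise independent. Then with probability at least $1-k^{-1/4}$,
\[
 v_{s'}^2e_{s'}\le v_s^2e_s+2k^{-1/4}.
\]
\end{lemma}

\begin{proof}
Put $\Delta=s'-s$ and $W=(S_s-\Delta\Sigma)^{-1}$, a fixed matrix with
$\|W\|\le1/v_{s'}$. Since
$\Delta\Sigma\preceq\theta v_{s'}I\preceq\theta S_s$, we have
$W_s\preceq W\preceq(1-\theta)^{-1}W_s$. As $e_s\le k^{-1/10}$, this gives
$\|\tau W-I\|\le1/8$.

Let $N$ be the part of $M$ formed from the new rows. By the Woodbury
identity,
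\[
 W_{s'}=W-WN^*H^{-1}NW,\qquad H=U\otimes I_\Delta+NWN^*.
\]
By \eqref{eq:means}, $\|\E H-I\|\le1/8$. Apply Lemma~\ref{lem:gram} to
$Z=NW^{1/2}$, for which $\sigma_1\le2$ and
$\sigma_2\le\Delta/(kv_{s'})\le\theta$. If $c_0$ is small enough and $k$
is large, then
\begin{equation}\label{eq:Hmoment}
 \bigl(\E\|H-I\|^q\bigr)^{1/q}
 \le\tfrac18+C_0q\bigl(\sqrt{2\theta}+\theta+\eta^{-1}\sqrt{n/k}\bigr)\le\tfrac14.
\end{equation}

Truncate the Neumann series of $H^{-1}$, and define
\[
 F=\tau\Bigl(W-WN^*\sum_{j=0}^{q/2-1}(I-H)^j\,NW\Bigr).
\]
This is a polynomial of degree at most $q$ in the new signs, and
\[
 F-\tau W_{s'}=\tau\bigl(WN^*H^{-1/2}(I-H)^{q/2}H^{-1/2}NW\bigr).
\]
Because $WN^*H^{-1}NW\preceq W$, for every outcome we have
$\|F-\tau W_{s'}\|\le\eta^{-1}\|I-H\|^{q/2}$. By \eqref{eq:Hmoment},
\begin{equation}\label{eq:approx}
 \E\|F-\tau W_{s'}\|_F^2\le n\eta^{-2}4^{-q}\le k^{-10}.
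\end{equation}
This holds for every $2q$-wise independent distribution, including the
fully independent one.

Let $\bar Q$ be the matrix of Lemma~\ref{lem:indep}. Under full
independence, that lemma and \eqref{eq:approx} give
$(\E\|F-\bar Q\|_F^2)^{1/2}\le k^{-2/5}+k^{-5}$. The polynomial
$\|F-\bar Q\|_F^2$ has degree at most $2q$, so the same bound holds under
the given distribution. Using \eqref{eq:approx} once more,
\[
 \bigl(\E\|\tau W_{s'}-\bar Q\|_F^2\bigr)^{1/2}\le2k^{-2/5}.
\]
By Markov's inequality, $\|\tau W_{s'}-\bar Q\|\le k^{-1/4}$ except with
probability $4k^{-3/10}\le k^{-1/4}$. The bound on $\|\bar Q-I\|$ in
Lemma~\ref{lem:indep} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:law}]
Apply Lemma~\ref{lem:block} to the blocks in order, conditioning each
time on the earlier blocks. Except with probability
$Jk^{-1/4}\le k^{-1/10}$, induction gives
$v_{s_j}^2e_{s_j}\le2jk^{-1/4}\le k^{-1/8}$ for all $j\le J$. In
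particular $e_K\le\eta^{-2}k^{-1/8}\le k^{-1/10}$.
\end{proof}

\section{From the Dyson law to scaling}\label{sec:list}

In this section we prove Theorem~\ref{thm:list}. We first show that
\eqref{eq:dyson} has a solution and that the solution is stable.

\subsection{Existence and stability}

\begin{lemma}\label{lem:exist}
If $\capa(A)>0$ and $\alpha>1$, then \eqref{eq:dyson} has a solution
$Q\succ0$.
\end{lemma}

\begin{proof}
The solutions are the critical points of
$f(Q)=\alpha\log\det(I+\Phi(Q))-\log\det Q$. We have
\[
 f(Q)\ge(\alpha-1)\log\det(I+\Phi(Q))+\log\capa(A),\qquad f(Q)\ge-\log\det Q.
\]
On a sublevel set of $f$, the first inequality bounds
$\tr\Phi(Q)=\langle\Phi^*(I),Q\rangle$. Moreover $\Phi^*(I)\succ0$: if
the $A_l$ had a common kernel vector $x$, the matrices $I+txx^*$ would
show that $\capa(A)=0$. So $Q$ is bounded. The second inequality bounds
$\det Q$ away from zero. Thus sublevel sets are compact, and $f$ attains
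its minimum.
\end{proof}

\begin{lemma}\label{lem:stable}
Suppose that $\Psi(I)\preceq I$ and $\alpha\Psi^*(I)=I$, where
$1<1+\delta\le\alpha\le1+1/(2n)$. Then there is a Hermitian $\Gamma$ with
\[
 \Gamma-\alpha\Psi^*\Psi(\Gamma)=I,\qquad \|\Gamma\|\le2n^2/\delta.
\]
\end{lemma}

\begin{proof}
Let $X$ be Hermitian, $Y=\Psi(X)$ and $U=I-\Psi(I)$. Expanding the
squares gives
\[
 \mathcal E:=\sum_l\|YB_l-B_lX\|_F^2+\tr(UY^2)
 =\frac{\|X\|_F^2}\alpha-\|Y\|_F^2
 =\frac1\alpha\bigl\langle X,X-\alpha\Psi^*\Psi(X)\bigr\rangle.
\]
Use eigenbases of $Y$ and $X$, with eigenvalues $y_i$ and $x_j$. Put
$w_{ij}=\sum_l|(B_l)_{ij}|^2$ and $u_i=U_{ii}\ge0$. Then
\[
 \mathcal E=\sum_{i,j}w_{ij}(y_i-x_j)^2+\sum_iu_iy_i^2,\qquad
 u_i+\sum_jw_{ij}=1,\qquad \sum_iw_{ij}=\frac1\alpha.
\]
This is the Dirichlet energy of a weighted graph on $n$ row vertices,
$n$ column vertices and one ground vertex. The ground vertex has value
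$0$ and is joined to row $i$ with weight $u_i$.

Consider a cut whose side away from the ground is nonempty and consists
of $r$ rows and $c$ columns. Subtracting the weighted degrees of these
columns from those of these rows cancels the internal edges. So the cut
has weight at least $|r-c/\alpha|$. This is at least $\delta/\alpha$: if
$r=0$ then $c\ge1$, and otherwise $(\alpha-1)r\in[\delta,1/2]$, so
$\alpha r$ is at distance at least $\delta$ from every integer.

Sort the $2n+1$ vertex values, and let $d_1,\dots,d_{2n}$ be the
consecutive differences. They sum to at least $\|X\|$, and each one
corresponds to a cut. The squared difference along an edge is at least
the sum of $d_t^2$ over the cuts that it crosses. Therefore
\[
 \bigl\langle X,X-\alpha\Psi^*\Psi(X)\bigr\rangle=\alpha\mathcal E
 \ge\delta\sum_td_t^2\ge\frac{\delta\|X\|^2}{2n}.
\]
Hence $\id-\alpha\Psi^*\Psi$ is invertible and $\Gamma$ exists. Taking
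$X=\Gamma$ gives $\delta\|\Gamma\|^2/(2n)\le\tr\Gamma\le n\|\Gamma\|$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:list}}
Let $\delta=1/\lceil4n/\varepsilon\rceil$ and $h=C_1mn^2/\delta$, where
$C_1$ is a sufficiently large absolute integer. Set
\begin{gather*}
 \beta=h^{-4},\qquad \zeta=h^{-6},\qquad \eta=h^{-12},\qquad k=h^{1200},\\
 K=(1+\delta)k,\qquad \alpha=\frac{1+\delta}{1-\eta},\qquad
 K'=\lfloor\alpha k(1-\beta-7\zeta)\rfloor,\qquad \mu=1-\frac{K'}{\alpha k}.
\end{gather*}
Then $k$ and $K$ are integers, and
\[
 1+\delta\le\alpha\le1+2\delta\le1+\frac1{2n},\qquad
 \beta+7\zeta\le\mu\le\beta+8\zeta,\qquad k\le K'<K.
\]
Use the generator of Section~\ref{sec:gen} with the union of the cut
points for $(K,\eta)$ and those for $(K',\zeta)$. The resulting matrices
are $\eta$-admissible. Their first $K'$ rows are $\zeta$-admissible and
independent of the remaining rows. The list consists of the outputs on
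all seeds, which have length $O(\log^5(nm/\varepsilon))$.

Fix $A$ with $\capa(A)>0$, and let $Q$ solve \eqref{eq:dyson}. Put
$U=(I+\Phi(Q))^{-1}$ and $B_l=U^{1/2}A_lQ^{1/2}$. Then
\[
 0\prec U\preceq I,\qquad U+\Psi(I)=I,\qquad \alpha\Psi^*(I)=I.
\]
Define $R_r=k^{-1/2}\sum_lB_l\otimes g_{l,r}$ as before, and let
\[
 S=\sum_{r\le K}R_r^*U^{-1}R_r,\qquad S'=\sum_{r\le K'}R_r^*U^{-1}R_r.
\]
For the matrix $M$ of Theorem~\ref{thm:list} we have
\begin{equation}\label{eq:gauge}
 S=(Q^{1/2}\otimes I)\,M^*M\,(Q^{1/2}\otimes I).
\end{equation}

\head{Step 1: the regularized inverse.}
Apply Theorem~\ref{thm:law} to $B$ and $U$, with $I$ in the role of $Q$.
Then $P=I$ and $V=\eta I$. Except with probability $k^{-1/10}$,
\begin{equation}\label{eq:reg}
 \bigl\|\tau\bigl((S+\eta I)^{-1}\bigr)-I\bigr\|\le k^{-1/10}.
\end{equation}

\head{Step 2: $S'$ has few small eigenvalues.}
Take $\Gamma$ from Lemma~\ref{lem:stable}, so that $\|\Gamma\|\le h$. Put
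\[
 Q'=I+\beta\Gamma,\qquad P'=(U+\Psi(Q'))^{-1}=(I+\beta\Psi(\Gamma))^{-1},
\]
and
\[
 V'=Q'^{-1}-\frac{K'}k\Psi^*(P')
 =\bigl[Q'^{-1}-\alpha\Psi^*(P')\bigr]+\mu\alpha\Psi^*(P').
\]
Both $\beta\Gamma$ and $\beta\Psi(\Gamma)$ have norm at most
$h^{-3}=\sqrt\zeta$. We use $\|(I+X)^{-1}-I+X\|\le2\|X\|^2$ for
$\|X\|\le1/2$, and the fact that $\alpha\Psi^*$ is positive and unital.
By the equation for $\Gamma$, the bracket is within $4\zeta$ of
$-\beta I$. The last term is within $2\mu h^{-3}\le\zeta$ of $\mu I$.
Therefore
\[
 \zeta Q'^{-1}\preceq2\zeta I\preceq V'\preceq13\zeta I.
\]
Theorem~\ref{thm:law} thus applies to the first $K'$ rows, with $Q'$ and
$\zeta$. Except with probability $k^{-1/10}$,
\[
 \tr(13\zeta I+S')^{-1}\le\tr(V'\otimes I+S')^{-1}\le2nk.
\]
On this event, the spectral projection $\Pi$ of $S'$ for the interval
$[0,\zeta]$ has rank at most $28n\zeta k$.

\head{Step 3: the remaining rows lift them.}
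Condition on the first $K'$ rows, assuming the event of Step~2. Let
$N=k^{-1/2}\sum_lB_l\otimes G_l''$, where $G_l''$ consists of the last
$K-K'$ rows of $G_l$. These signs are $2q$-wise independent. By
\eqref{eq:means},
\[
 \E N^*N=(\mu-\eta)I,\qquad \E NN^*\preceq I,\qquad
 \|\E N\Pi N^*\|\le\|\tau\Pi\|\le28h^{-5},
\]
and $\beta\le\mu-\eta\le2\beta$. For $Z=\Pi N^*$, the bound in
Lemma~\ref{lem:gram} is $O(h^{-9/2}\log h)\le\beta/4$. For $Z=N$, it is
$O(h^{-2}\log h)\le1/2$. By Markov's inequality, except with probability
$2^{1-q}$,
\[
 \Pi N^*N\Pi\succeq\tfrac\beta2\Pi,\qquad \|N\|^2\le2.
\]
For any vector $x$, put $y=x-\Pi x$. Then $\|y\|^2\le x^*S'x/\zeta$ and
\[
 \tfrac\beta2\|\Pi x\|^2\le\|N\Pi x\|^2\le2\|Nx\|^2+4\|y\|^2.
\]
It follows that $\|x\|^2\le9(\beta\zeta)^{-1}x^*(S'+N^*N)x$. Since
$U^{-1}\succeq I$,
\begin{equation}\label{eq:edge}
 S\succeq S'+N^*N\succeq\tfrac19h^{-10}I.
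\end{equation}

\head{Step 4: conclusion.}
With probability at least $1-2k^{-1/10}-2^{1-q}\ge1/2$, both
\eqref{eq:reg} and \eqref{eq:edge} hold. Then $M$ has full column rank,
and
\[
 (S+\eta I)^{-1}\preceq S^{-1}\preceq(1+9h^{-2})(S+\eta I)^{-1}.
\]
Hence $\|\tau(S^{-1})-I\|\le\delta$. By \eqref{eq:gauge}, the matrix
$\widehat Q=\tau((M^*M)^{-1})$ satisfies
$(1-\delta)Q\preceq\widehat Q\preceq(1+\delta)Q$. Positive capacity gives
$\Phi(\widehat Q)\succ0$, and $\Phi(\widehat Q)\preceq(1+\delta)U^{-1}$.
So \eqref{eq:dyson} yields
\[
 \Phi^*\bigl(\Phi(\widehat Q)^{-1}\bigr)\succeq\frac{\Phi^*(U)}{1+\delta}
 =\frac{Q^{-1}}{(1+\delta)\alpha}
 \succeq\frac{1-\delta}{(1+\delta)(1+2\delta)}\,\widehat Q^{-1}
 \succeq(1-4\delta)\widehat Q^{-1}.
\]
As $4\delta\le\varepsilon$, the matrix $\widehat Q$ is an
$\varepsilon$-scaling. \qed

\section{Algorithms and applications}\label{sec:alg}

\subsection{Proof of Theorem~\ref{thm:main}}
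Take the list of Theorem~\ref{thm:list} for the error
$\varepsilon'=1/\lceil n^2/\varepsilon\rceil$. Condition
\eqref{eq:scaling} is unchanged when $Q$ is multiplied by a positive
scalar, so we may drop the factor $k^{-1/2}$ from $M$. For all members
of the list in parallel, test whether $M^*M$ is invertible, compute
$Q=\tau((M^*M)^{-1})$, and test \eqref{eq:scaling} with $\varepsilon'$.
Each branch is a constant number of exact matrix operations on data of
length $(nmb/\varepsilon)^{O(1)}$, and takes depth
$O(\log^2(nmb/\varepsilon))$. Selecting the first successful branch takes
depth $O(\log^5(nm/\varepsilon))$.

If no branch succeeds, then $\capa(A)=0$ by Theorem~\ref{thm:list}.
Otherwise Lemma~\ref{lem:cert} shows that $\capa(A)>0$ and gives the
stated estimate, because $(1-n\varepsilon')^n\ge1-\varepsilon$. \qed

\subsection{Proof of Corollary~\ref{cor:BL}}
We follow the reduction of \cite{GGOWBL}. Write $p_j=a_j/a$ and
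$n=ad=\sum_ja_jd_j$, doubling $a$ if necessary so that $n\ge2$. For a
matrix $X$ on $\mathbb R^d\otimes\mathbb R^a$, let $X_0$ be the sum of
its $a$ diagonal blocks. Define
\[
 \Phi(X)=\bigoplus_j(L_jX_0L_j^*)^{\oplus a_j}.
\]
This map comes from a tuple of $a\sum_ja_j$ rational $n\times n$
matrices, each having a single nonzero block equal to some $L_j$.
Fischer's inequality and the concavity of $\log\det$ give
$\det X\le\det(X_0/a)^a$, with equality for $X=(X_0/a)\otimes I$. By
\eqref{eq:BL}, the capacity of the tuple is $a^n\mathrm{BL}^{-2a}$.
Theorem~\ref{thm:main} therefore decides finiteness and approximates
$\mathrm{BL}$.

Let $X$ be an $\varepsilon$-scaling. Put $Q=X_0$ and
$Y=\sum_jp_jL_j^*(L_jQL_j^*)^{-1}L_j$. Condition \eqref{eq:scaling} reads
$aY\otimes I\succeq(1-\varepsilon)X^{-1}$. Inverting it and summing the
diagonal blocks gives $Q\succeq(1-\varepsilon)Y^{-1}$, which is the
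required inequality. \qed

\subsection{Proof of Theorem~\ref{thm:gap}}
Compute an $\varepsilon_0$-scaling by Theorem~\ref{thm:main}, with
$\varepsilon_0=c_1g^3/n$ for a small absolute constant $c_1$. Then apply
$\lceil\log_2p\rceil$ Newton steps $Q\mapsto Q^+=\mathcal L_Q^{-1}(Q)$.
Here $\mathcal L_Q$ is the linear map on Hermitian matrices given by
\begin{align*}
 \mathcal L_Q(X)&=X-\mathcal F'(Q)X+\tfrac1n\tr(Q^{-1}X)\,Q,\\
 \mathcal F'(Q)X&=\mathcal F(Q)\,
 \Phi^*\bigl(\Phi(Q)^{-1}\Phi(X)\Phi(Q)^{-1}\bigr)\,\mathcal F(Q).
\end{align*}
Both this step and condition \eqref{eq:scaling} are preserved under
replacing $A$ by its doubly stochastic scaling $B$ and $Q$ by
$Q_*^{-1/2}QQ_*^{-1/2}$. Also $(tQ)^+=tQ^+$ for $t>0$. In the analysis we
may therefore assume $A=B$ and $Q_*=I$, and rescale each iterate freely.
Put $\mathcal T=\Psi^*\Psi$.

We first locate the starting point. Choi's inequality \cite{Choi} states
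that $\Psi(Q)^{-1}\preceq\Psi(Q^{-1})$ for a positive unital map $\Psi$
and $Q\succ0$. It is the operator form of the arithmetic--harmonic mean
inequality used in \cite{He}. Together with \eqref{eq:scaling}, it gives
$\mathcal T(X)\succeq(1-\varepsilon_0)X$ for $X=Q^{-1}$. Normalize so
that $\tr X=n$, and pair this inequality with $X$:
\[
 g\|X-I\|_F^2\le\langle X,X-\mathcal T(X)\rangle
 \le\varepsilon_0\bigl(n+\|X-I\|_F^2\bigr).
\]
Hence $\|X-I\|_F^2\le2c_1g^2$ and $\|Q-I\|_F\le3\sqrt{c_1}\,g$.

Now consider a step from a point with $e=\|Q-I\|_F\le1/10$. The maps
$\Psi$ and $\Psi^*$ are contractions in Frobenius norm, and inversion has
bounded first and second derivatives near $I$. So $\mathcal F''$ is
bounded by an absolute constant on this ball. By homogeneity,
$\mathcal F'(Q)Q=\mathcal F(Q)$, and Taylor's formula at $Q$ gives
$I=\mathcal F(I)=\mathcal F'(Q)I+O(e^2)$. Thus, for an absolute $C\ge10$
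and $c=\tr(Q^{-1})/n$,
\[
 \|\mathcal L_Q-\mathcal L_I\|_{F\to F}\le Ce,\qquad
 \|\mathcal L_Q(I)-cQ\|_F\le Ce^2.
\]
The map $\mathcal L_I$ is the identity on scalar matrices and equals
$\id-\mathcal T$ on traceless ones, so its inverse has norm at most
$1/g$. If $e\le g/(4C)$, then $\|\mathcal L_Q^{-1}\|_{F\to F}\le2/g$ and
\[
 \|cQ^+-I\|_F\le2Ce^2/g.
\]
For small $c_1$, the quantity $2Ce/g$ is initially at most $1/2$, and
after $j$ steps it is at most $2^{-2^j}$. This proves the accuracy claim.

Finally let $\lambda=\log(nmbp/g)$. We use exact rational arithmetic.
Each step multiplies the bit length by at most $(nm)^{O(1)}$, so all data
have length $2^{O(\lambda^2)}$. Each of the $O(\lambda)$ steps thus takes
depth $O(\lambda^4)$. The starting point takes depth $O(\lambda^5)$,
which is also the total. \qed

\section*{AI methodology}
The proofs and the text were produced by an AI model, Claude. They have
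not been independently verified.

\begin{thebibliography}{99}
\bibitem{AGLOW} Z. Allen-Zhu, A. Garg, Y. Li, R. Oliveira, A. Wigderson. Operator scaling via geodesically convex optimization, invariant theory and polynomial identity testing. STOC 2018.
\bibitem{ALOW} Z. Allen-Zhu, Y. Li, R. Oliveira, A. Wigderson. Much faster algorithms for matrix scaling. FOCS 2017.
\bibitem{AEKN} J. Alt, L. Erd\H{o}s, T. Kr\"uger, Y. Nemish. Location of the spectrum of Kronecker random matrices. arXiv:1706.08343.
\bibitem{BSS} J. Batson, D. Spielman, N. Srivastava. Twice-Ramanujan sparsifiers. SIAM J. Comput. 41, 2012.
\bibitem{Ber} S. Berkowitz. On computing the determinant in small parallel time using a small number of processors. Inform. Process. Lett. 18, 1984.
\bibitem{Bor} A. Borodin. On relating time and space to size and depth. SIAM J. Comput. 6, 1977.
\bibitem{BCP} A. Borodin, S. Cook, N. Pippenger. Parallel computation for well-endowed rings and space-bounded probabilistic machines. Inform. and Control 58, 1983.
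\bibitem{Buc} A. Buchholz. Optimal constants in Khintchine type inequalities for fermions, Rademachers and $q$-Gaussian operators. Bull. Pol. Acad. Sci. Math. 53, 2005.
\bibitem{CGGRT} A. Chatterjee, S. Ghosh, R. Gurjar, R. Raj, T. Thierauf. Bipartite matching is in NC. ECCC TR26-100, 2026.
\bibitem{Choi} M.-D. Choi. A Schwarz inequality for positive linear maps on $C^*$-algebras. Illinois J. Math. 18, 1974.
\bibitem{CMTV} M. Cohen, A. Madry, D. Tsipras, A. Vladu. Matrix scaling and balancing via box constrained Newton's method and interior point methods. FOCS 2017.
\bibitem{FGT} S. Fenner, R. Gurjar, T. Thierauf. Bipartite perfect matching is in quasi-NC. STOC 2016.
\bibitem{For} J. Forster. A linear lower bound on the unbounded error probabilistic communication complexity. J. Comput. System Sci. 65, 2002.
\bibitem{GGOWBL} A. Garg, L. Gurvits, R. Oliveira, A. Wigderson. Algorithmic and optimization aspects of Brascamp--Lieb inequalities, via operator scaling. Geom. Funct. Anal. 28, 2018.
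\bibitem{GGOW} A. Garg, L. Gurvits, R. Oliveira, A. Wigderson. Operator scaling: theory and applications. Found. Comput. Math. 20, 2020.
\bibitem{Gur} L. Gurvits. Classical complexity and quantum entanglement. J. Comput. System Sci. 69, 2004.
\bibitem{HP} U. Haagerup, G. Pisier. Bounded linear operators between $C^*$-algebras. Duke Math. J. 71, 1993.
\bibitem{HT} U. Haagerup, S. Thorbj{\o}rnsen. Random matrices and $K$-theory for exact $C^*$-algebras. Doc. Math. 4, 1999.
\bibitem{HLN} W. Hachem, P. Loubaton, J. Najim. Deterministic equivalents for certain functionals of large random matrices. Ann. Appl. Probab. 17, 2007.
\bibitem{He} K. He. Global Sinkhorn convergence and spectral stability of matrix scaling. arXiv:2611.08963.
\bibitem{KS} S. Kopparty, S. Saraf. On the CGGRT criterion for detecting bipartite perfect matchings in NC. arXiv:2607.15554.
\bibitem{LK} B. Landa, Y. Kluger. The Dyson equalizer: adaptive noise stabilization for low-rank signal detection and recovery. Preprint, 2023.
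\bibitem{Lieb} E. Lieb. Gaussian kernels have only Gaussian maximizers. Invent. Math. 102, 1990.
\bibitem{LSW} N. Linial, A. Samorodnitsky, A. Wigderson. A deterministic strongly polynomial algorithm for matrix scaling and approximate permanents. Combinatorica 20, 2000.
\bibitem{LST} C.-H. Liu, A. Sidford, T.-W. Tu. Near-optimal parallel $M$-matrix scaling. arXiv:2610.22302.
\bibitem{MS} T. Mai, R. Speicher. Fuglede--Kadison determinants of matrix-valued semicircular elements and capacity estimates. arXiv:2406.15922.
\bibitem{SK} R. Sinkhorn, P. Knopp. Concerning nonnegative matrices and doubly stochastic matrices. Pacific J. Math. 21, 1967.
\bibitem{SW} P. von Soosten, S. Warzel. Random characteristics for Wigner matrices. Electron. Commun. Probab. 24, 2019.
\bibitem{Ver} R. Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.
\bibitem{WZ} A. Wigderson, D. Zuckerman. Expanders that beat the eigenvalue bound: explicit construction and applications. Combinatorica 19, 1999.
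\end{thebibliography}

\end{document}
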